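\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\begin{abstract}
We determine the second order term in the spectral asymptotics of Liouville quantum gravity. Berestycki and Wong showed that the number $N(\lambda)$ of Dirichlet eigenvalues up to $\lambda$ in a domain $D$ is asymptotic to $c_\gamma\lambda\mu(D)$, where $\mu$ is the Liouville measure. For every $\gamma\in(0,2)$ we prove that the remainder, divided by $\sqrt{\lambda\mu(D)}$, converges in distribution to a centred normal variable. The limit is independent of the field, and its variance is strictly positive and depends only on $\gamma$. The second term in Weyl's law is therefore random, and comes from the bulk and not from the boundary. The result concerns the counting function itself, without smoothing. The key observation is that cutting the surface along a straight line changes $N(\lambda)$ by much less than $\sqrt\lambda$. This allows branching process methods, developed for finitely ramified fractals, to be applied in two dimensions.
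\end{abstract}

\title[A central limit theorem for the spectrum of LQG]{A central limit theorem for the spectrum\\ of Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For a bounded open set $D\subset\R^2$, Weyl's law says that the number of eigenvalues of the Dirichlet Laplacian not exceeding $\lambda$ grows like $|D|\lambda/4\pi$. The next term is usually a boundary effect. For a smooth domain with few periodic billiard orbits it equals $-|\partial D|\sqrt\lambda/4\pi$, see \cite{Ivrii}. The conjecture of Berry \cite{Berry}, and the work that followed it such as \cite{Lapidus}, concerns what replaces this when the boundary is fractal.

When the space itself is random, the boundary has to compete with fluctuations in the bulk. Charmoy, Croydon and Hambly \cite{CCH} proved central limit theorems for the eigenvalue counting functions of certain random fractal strings and of the Brownian continuum random tree, whose Weyl law had been found in \cite{CH}. For the tree they left open whether the limiting variance is positive. Their tool is the general branching process, for which fluctuation results go back to \cite{JN} and have since been greatly extended in \cite{IKM}. The method applies because these spaces are finitely ramified. Removing finitely many points separates them into independent pieces, and each point changes the counting function by at most one. In the Euclidean plane a cut costs $\sqrt\lambda$ eigenvalues, which is as large as the fluctuations one would hope to see.

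Here we consider Liouville quantum gravity (LQG), the canonical random fractal geometry in two dimensions. Let $U\subset\R^2$ be a bounded open set and let $h$ be the Gaussian free field on $U$ with zero boundary values, normalised to have covariance $2\pi(-\Delta_U)^{-1}$. For $\gamma\in(0,2)$ the Liouville measure is
\[
\mu(dx)=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma h_\epsilon(x)}dx,
\]
where $h_\epsilon$ is the circle average \cite{DS}. Let $D\subseteq U$ be non-empty and open; the main case is $D=U$. The Dirichlet eigenvalues of LQG in $D$ are the numbers $\lambda$ for which some non-zero $u\in H^1_0(D)$ satisfies
\[
\int_D\nabla u\cdot\nabla v\,dx=\lambda\int_D uv\,d\mu\qquad\text{for all }v\in H^1_0(D).
\]
Up to a factor 2, they are the eigenvalues of Liouville Brownian motion \cite{Ber15,GRV} killed on leaving $D$. Write $N(\lambda)$ for the number of them that are at most $\lambda$, counted with multiplicity. Berestycki and Wong \cite[Theorem 1.1]{BW} proved that, for $D=U$,
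\begin{equation}\label{eq:BW}
\frac{N(\lambda)}{\lambda}\to c_\gamma\mu(D)\quad\text{in probability},\qquad c_\gamma=\frac1{\pi(4-\gamma^2)}.
\end{equation}
(They work with $\frac12\Delta$, so their constant is twice ours.) The nature of the remainder is one of the problems raised by their work; see also the survey \cite{Ber25}. Berestycki and Klein \cite{BK} have related the second term of the expected heat trace to the KPZ exponent of the boundary, and Wong \cite{Wong} has shown that at $\gamma=2$ the spectrum is no longer discrete. We know of no earlier result on the fluctuations of $N$.

Let $\delta(x)=\dist(x,D^c)$. We make the following assumption throughout.

\begin{assumption}\label{ass}
There are constants $C<\infty$ and $d\in[1,1+\gamma^2/8)$ such that
\[
|\{x\in D:\delta(x)<r\}|\le Cr^{2-d}\quad(r>0),\qquad
\int_D\frac{u^2}{\delta^2}\,dx\le C\int_D|\nabla u|^2dx\quad(u\in H^1_0(D)).
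\]
\end{assumption}

This holds for every bounded Lipschitz domain. By the Hardy inequality of \cite{Ancona}, it also holds for every bounded simply connected domain whose boundary has upper Minkowski dimension less than $1+\gamma^2/8$. Our result is as follows.

\begin{theorem}\label{thm:main}
Let $\gamma\in(0,2)$ and put $X(\lambda)=N(\lambda)-c_\gamma\lambda\mu(D)$.

(i) There exist $s<1/2$ and $C<\infty$ such that, for $\lambda\ge1$,
\[
\bE|X(\lambda)|\le C\lambda^{1/2}\quad\text{and}\quad|\bE X(\lambda)|\le C\lambda^s.
\]
Almost surely, $X(\lambda)=O(\lambda^{3/4+\epsilon})$ as $\lambda\to\infty$, for every $\epsilon>0$.

(ii) There is a constant $\sigma_\gamma\in(0,\infty)$, depending only on $\gamma$, such that as $\lambda\to\infty$
\[
\left(h,\ \frac{N(\lambda)-c_\gamma\lambda\mu(D)}{\sqrt{\lambda\mu(D)}}\right)\to(h,Z)\quad\text{in distribution},
\]
where $Z$ is normal with mean $0$ and variance $\sigma_\gamma^2$, and is independent of $h$.
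\end{theorem}

\begin{remark}
(1) We prove that the convergence in (ii) is stable, so it survives any absolutely continuous change in the law of $h$. Taking $\overline D\subset U$, it therefore holds for every field whose law near $\overline D$ is absolutely continuous with respect to that of a free field.

(2) The threshold $1+\gamma^2/8$ is the Euclidean dimension of a set which, by the KPZ relation \cite{DS}, meets about $\sqrt\lambda$ cells of Liouville mass $1/\lambda$. When $\overline D\subset U$ we expect that a rougher boundary dominates the fluctuations, but we do not prove this.

(3) The theorem says nothing about the local spacing of eigenvalues, which is the subject of the quantum chaos conjectures in \cite{BW}. We have no closed formula for $\sigma_\gamma$.
\end{remark}

The starting point of the proof is that $1<1+\gamma^2/8$. A straight line meets at most about $\lambda^s$ cells of mass $1/\lambda$, with $s<1/2$. We show that imposing a Dirichlet condition along the line changes $N(\lambda)$ by no more than this, in $L^p$ for some $p>2$. For this we combine the $L^p$ theory of the spectral shift function \cite{CHN} with an averaging argument in the spirit of \cite{Wegner}. The counting function then becomes a sum over dyadic squares of small characteristics. We follow \cite{CCH} in centring these and in deriving renewal equations for the mean and the variance. Unlike in \cite{CCH}, the individuals have function-valued types and neighbours are dependent. Positivity of the variance needs a separate argument, based on the fact that a small but very concentrated mass can carry a whole eigenvalue.

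Section 2 describes the branching structure and Section 3 bounds the cost of a cut. Section 4 contains a renewal theorem and the asymptotics of the mean. In Section 5 we show that the rescaled variance converges to a strictly positive limit, and in Section 6 we prove Theorem \ref{thm:main}.

\subsection*{Notation}
The letters $C$ and $c_i$ denote positive finite constants, and $C$ may change from line to line. We write $\|\cdot\|_p$ for the norm in $L^p(\bP)$ and $\square=(0,1)^2$. Squares are open, $x_Q$ is the lower left corner of $Q$, and two squares \emph{touch} if their closures meet. A dyadic square has \emph{level} $n$ if its side is $2^{-n}$, and $\cD_n$ is the set of those contained in $\square$. We set
\[
\xi(q)=2q+\tfrac12\gamma^2q(1-q),\qquad\kappa=\xi'(1)=2-\gamma^2/2.
\]
The function $\xi$ increases on $[0,1]$, and
\[
\xi(1/2)=1+\gamma^2/8,\qquad 2-\xi(q)=(1-q)(2-\gamma^2q/2).
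\]
In particular $\xi(q)>2$ for $1<q<4/\gamma^2$. We fix some $\bar q\in(1,4/\gamma^2)$.

\section{Liouville quantum gravity as a branching process}

\subsection{A scale decomposition}

Fix a smooth radial function $k\ge0$ on $\R^2$, supported in $B(0,1/2)$, with $\int k^2=1$. Put $k_t(x)=e^tk(e^tx)$. Let $W$ be a white noise on $\R\times\R^2$, let $\cF_n$ be generated by $W$ on $\{t\le n\log2\}$, and set
\[
g_{a,b}(x)=\int_a^b\!\int k_t(x-y)\,W(dt,dy).
\]
This stationary field has covariance $\int_a^b(k*k)(e^t(x-y))\,dt$. The integrand is at most $1$, equals $1$ when $x=y$, and vanishes when $|x-y|\ge e^{-t}$. The covariance of $g_{0,\infty}$ is $-\log|x-y|$ plus a smooth function of $x-y$.

Let $M^a$ be the Gaussian multiplicative chaos $e^{\gamma g_{a,\infty}}$, normalised so that its mean is Lebesgue measure, and let $M=M^0$. We use the following standard facts; see \cite{BP,RV}.
\begin{itemize}
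\item The chaos of a field does not depend on the regularisation used, and adding a continuous function $\chi/\gamma$ to the field multiplies it by $e^\chi$. Also $M=e^{\gamma g_{0,a}-\gamma^2a/2}M^a$.
\item For $0<q<4/\gamma^2$ and $Q\in\cD_n$ we have $\bE M(Q)^q\le C2^{-n\xi(q)}$.
\item Almost surely, $M$ and $\mu$ charge every open set, and give no mass to polar sets or to a given line. On bounded sets, $H_0^1$ embeds compactly in $L^2$ of either measure, using quasi-continuous versions (see also \cite{BW}).
\end{itemize}

\subsection{Types and offspring}

A \emph{type} is a function $\psi\in C^1(\overline\square)$. We associate with it the random measure $\nu=e^\psi M$ on $\square$. Divide $\square$ into $L^2$ equal squares. For each such square $Q$ define
\begin{equation}\label{eq:offspring}
\psi_Q(z)=(\psi+\gamma g_{0,\log L})(x_Q+z/L)-(2+\gamma^2/2)\log L,
\end{equation}
and $M_Q(\cdot)=L^2M^{\log L}(x_Q+\cdot/L)$. The dilation taking $Q$ to $\square$ maps $\nu|_Q$ to $e^{\psi_Q}M_Q$. Here $M_Q$ is a copy of $M$ independent of the noise before time $\log L$.

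Taking $L=2^n$ gives a branching process indexed by the dyadic squares. If $Q$ has level $n$, then its type is $\cF_n$-measurable. Given $\cF_n$, everything that happens inside $Q$ depends only on the noise after time $n\log 2$ and within distance $2^{-n-1}$ of $Q$. So two families of squares of level $n$ evolve independently given $\cF_n$, provided that no square of one touches a square of the other.

We think of $m=e^{\psi(0)}$ as the size of the type. For a deterministic function $F$ of the type we write
\[
F=O(m^q)\quad\text{if}\quad|F(\psi)|\le C\exp\big(q\psi(0)+C\|\nabla\psi\|_\infty\big)\ \text{ for all }\psi .
\]
This is a statement about small $m$ as well as large $m$. If it holds for two values of $q$, then it holds for all values between them.

\begin{lemma}\label{lem:gauss}
Let $\varphi$ be a smooth centred Gaussian field on $\overline\square$, and suppose that the derivatives of orders $1$ to $6$ of its covariance are bounded by $C_0$. Then, for $q,C_1\ge0$,
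\[
\bE\exp\big(q\varphi(0)+C_1\|\nabla\varphi\|_\infty\big)\le C\exp\big(\tfrac12q^2\Var\varphi(0)\big),
\]
where $C$ depends only on $q$, $C_0$ and $C_1$.
\end{lemma}

\begin{proof}
Sobolev's inequality bounds $\bE\|\nabla\varphi\|_\infty$, and Gaussian concentration then bounds all exponential moments of $\|\nabla\varphi\|_\infty$. Weighting the law by $e^{q\varphi(0)}$ adds the function $q\,\bE[\varphi(0)\varphi(\cdot)]$ to $\varphi$. Its gradient is bounded.
\end{proof}

The lemma applies to $g_{0,\log L}(x_Q+\cdot/L)$, uniformly in $L$. Hence, with constants independent of $L$ and $Q$,
\begin{equation}\label{eq:weight}
F=O(m^q)\quad\Longrightarrow\quad\bE|F(\psi_Q)|\le L^{-\xi(q)}O(m^q).
\end{equation}

The next lemma shows that a change of type can be absorbed by the noise.

\begin{lemma}\label{lem:CM}
For each $\chi\in C^1(\overline\square)$ with $\|\chi\|_{C^1}\le1$ there is a random variable $Z_\chi$ such that
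\[
\bE\,\Phi[e^\chi M]=\bE\big[\Phi[M]Z_\chi\big]
\]
for every non-negative measurable function $\Phi$ of a measure on $\square$. Moreover $\|Z_\chi-1\|_r\le C_r\|\chi\|_{C^1}$ for every $1\le r<\infty$.
\end{lemma}

\begin{proof}
Extend $\chi$ to a compactly supported Lipschitz function on $\R^2$ with $\|\chi\|_{H^1}\le C\|\chi\|_{C^1}$. Regard the Fourier transform $\hat k$ as a function of the radius. Since $\hat k(0)>0$, the spectral density of $g_{0,\infty}$ satisfies
\[
\Sigma(\omega)=\int_0^\infty\hat k_t(\omega)^2dt=|\omega|^{-2}\int_0^{|\omega|}\hat k(r)^2r\,dr\ge\frac{c_1}{1+|\omega|^2}.
\]
For $t>0$ let $w(t,\cdot)$ have Fourier transform $\hat k_t\hat\chi/(\gamma\Sigma)$, and let $w=0$ for $t\le 0$. Then $\|w\|_{L^2}\le C\|\chi\|_{H^1}$, and adding $w$ to $W$ adds $\chi/\gamma$ to $g_{0,\infty}$. By the Cameron--Martin theorem we may take $Z_\chi=\exp(W(w)-\|w\|_{L^2}^2/2)$.
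\end{proof}

\subsection{Application to the Gaussian free field}

A dilation of $U$ multiplies all eigenvalues by a constant and divides $\mu(D)$ by the same constant. We may therefore assume that $\diam U\le1$. The following construction is the finite range decomposition of \cite{Bau}.

\begin{lemma}\label{lem:GFF}
The field $h$ can be built from $W$ so that the following holds for all $\lambda>0$. Let $Q$ be a dyadic square of level $n$ with $\dist(Q,U^c)\ge2^{1-n}$. Then the dilation taking $Q$ to $\square$ maps $\lambda\mu|_Q$ to $e^{\psi_Q}M_Q$, for an $\cF_n$-measurable type $\psi_Q$. The types of the dyadic subsquares of $Q$ are obtained from $\psi_Q$ by the offspring rule. Finally,
\begin{equation}\label{eq:weightGFF}
F=O(m^q)\quad\Longrightarrow\quad\bE|F(\psi_Q)|\le C\lambda^q2^{-n\xi(q)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $k^U_t$ be the kernel of the operator $e^{-t}\hat k(e^{-t}\sqrt{-\Delta_U})$, and put
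\[
h(x)=\int_\R\int_U k_t^U(x,y)\,W(dt,dy).
\]
Since $\int_0^\infty\hat k(r)^2r\,dr=2\pi$, the covariance of $h$ is $2\pi(-\Delta_U)^{-1}$. The even function $\hat k$ is the one-dimensional Fourier transform of a function supported in $[-1/2,1/2]$, namely a marginal of $k$. By finite speed of propagation for the wave equation, $k_t^U(x,y)=k_t(x-y)$ whenever $\dist(x,U^c)>e^{-t}/2$.

Near $Q$ we therefore have $h=h_n+g_{n\log2,\infty}$, where $h_n$ is $\cF_n$-measurable. The covariance of $h_n$ is the difference of those of the other two fields. It equals
\[
n\log2+\Gamma(2^n(x-y))+H(x,y),
\]
where $\Gamma$ is a fixed smooth function and $H(x,y)=E_x\log|\beta-y|$, with $\beta$ the exit point from $U$ of a Brownian motion started at $x$. The function $H$ is non-positive, symmetric and harmonic in each variable. Differentiating the formula in $y$, and then using harmonicity in $x$, shows that its derivatives of order $j\ge1$ are at most $C_j2^{nj}$ on $Q\times Q$. So $h_n$ is smooth, and Lemma \ref{lem:gauss} applies to $h_n(x_Q+2^{-n}\cdot)$, whose variance is at most $n\log2+C$.

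On $Q$ we have $\mu=c_22^{-n\gamma^2/2}e^{\gamma h_n}M^{n\log2}$, with $c_2$ depending only on $k$ and $\gamma$. All the claims follow on taking
\[
\psi_Q=\log(c_2\lambda)+\gamma h_n(x_Q+2^{-n}\cdot)-(2+\gamma^2/2)n\log2.\qedhere
\]
\end{proof}

The \emph{Whitney squares} of a bounded open set $V$ are the maximal dyadic squares $Q$ with $\dist(Q,V^c)\ge2\diam Q$. They cover $V$ up to their edges, and the distance to $V^c$ is comparable to $\diam Q$ on each of them. Let $\cW$ be the set of Whitney squares of $D$. Lemma \ref{lem:GFF} applies to all of them, and by Assumption \ref{ass} at most $C2^{nd}$ of them have level $n$.

\section{The cost of a cut}

\subsection{Bracketing}

Let $\nu$ be one of the measures above and let $V$ be a bounded open set. Give $H^1_0(V)$ the norm $(\int|\nabla u|^2)^{1/2}$, and let $J_V$ be its embedding in $L^2(\nu)$. Then $G_V=J_VJ_V^*$ is the integral operator on $L^2(\nu)$ whose kernel is the Green function of $V$. For a positive compact operator $T$, let $\mathsf n(T)$ be its number of eigenvalues in $[1,\infty)$. We put
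\[
N_V[\nu]=\mathsf n(G_V),\qquad\text{so that}\qquad N(\lambda)=N_D[\lambda\mu].
\]

For a square $Q$, let $\mathcal H_Q$ be the Hilbert space of harmonic functions on $Q$ for which
\[
\|u\|_Q^2=\int_Q|\nabla u|^2dx+\frac1{|Q|}\int_Qu^2dx
\]
is finite. Let $I_Q$ be its embedding in $L^2(Q,\nu)$ and put $B_Q=I_QI_Q^*$. We will see below that this operator is almost surely compact. For a constant $\Lambda$, set
\[
\Xi_Q[\nu]=\mathsf n(G_Q+\Lambda B_Q)-\mathsf n(G_Q).
\]
Both $N_Q[\nu]$ and $\Xi_Q[\nu]$ depend only on $\nu|_Q$. They are unchanged when $Q$ and $\nu$ are translated or dilated together. We omit the subscript when $Q=\square$.

\begin{lemma}\label{lem:bracket}
Let $\mathcal Q$ be a family of disjoint squares in $V$ whose union has full $\nu$-measure in $V$. Suppose that $\sum_{Q\in\mathcal Q}\|u\|_Q^2\le\Lambda\int_V|\nabla u|^2$ for all $u\in H_0^1(V)$. Then
\[
0\le N_V[\nu]-\sum_{Q\in\mathcal Q}N_Q[\nu]\le\sum_{Q\in\mathcal Q}\Xi_Q[\nu].
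\]
\end{lemma}

\begin{proof}
The orthogonal complement $\mathcal K$ of $\bigoplus_QH^1_0(Q)$ in $H_0^1(V)$ consists of functions that are harmonic in each $Q$. With $I=J_V|_{\mathcal K}$ we have $G_V=\bigoplus_QG_Q+II^*$. The map $I$ is the composition of the restriction $\mathcal K\to\bigoplus_Q\mathcal H_Q$, which has norm at most $\Lambda^{1/2}$, with $\bigoplus_QI_Q$. Hence, as quadratic forms,
\[
\bigoplus_QG_Q\le G_V\le\bigoplus_Q(G_Q+\Lambda B_Q).
\]
The min-max principle completes the proof.
\end{proof}

We fix $\Lambda$ so large that the lemma applies to three families. The first is $\cW$, by the Hardy inequality in Assumption \ref{ass}. The other two are the divisions of $\square$ into $4$ and into $9$ equal squares, by the Poincar\'e inequality.

Let $\mathcal R_n$ be the set of Whitney squares of $\square$ of level $n$. There are at most $C2^n$ of them, all within distance $C2^{-n}$ of the sides of $\square$. For $0<s<1/2$ define
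\[
S[\nu]=\sum_{n\ge1}n\sum_{R\in\mathcal R_n}\nu(R)^s.
\]

\begin{lemma}\label{lem:shift}
If $S[\nu]<\infty$, then $B=B_\square$ is compact and
\[
\Big(\int_0^1\Xi[e^t\nu]^{1/s}dt\Big)^s\le CS[\nu].
\]
\end{lemma}

\begin{proof}
We first bound the eigenvalues $\beta_j$ of $B$. Let $R\in\mathcal R_n$ have centre $z_R$ and diameter $\rho$. On the disc $B(z_R,\rho)$, a function $u\in\mathcal H_\square$ has an expansion
\[
u(z)=u(z_R)+\sum_{j\ge1}\mathrm{Re}\big[a_j((z-z_R)/\rho)^j\big],\qquad\pi\sum_{j\ge1}j|a_j|^2\le\|u\|_\square^2.
\]
On $R$ the $j$th term is at most $2^{-j}\|u\|_\square$. Also $|\nabla u(z)|\le C\|u\|_\square/\dist(z,\square^c)$, and integrating from the centre of $\square$ gives $|u(z_R)|\le Cn\|u\|_\square$. So $I_\square$ is a sum, over $R$ and $j\ge0$, of operators of rank at most two and norm at most $Cn2^{-j}\nu(R)^{1/2}$. Because $2s\le1$, the sum of the singular values to the power $2s$ is a subadditive function of the operator \cite{McC}. This gives $\sum_j\beta_j^s\le CS[\nu]$.

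The rest of the argument is that of \cite{CHN}. Write $\Lambda B$ as a sum of positive rank one operators with traces $\Lambda\beta_j$, and add them to $G_\square$ one at a time. Let $\Xi_j(x)$ be the increase at the $j$th step in the number of eigenvalues that are at least $x$. Interlacing gives $\Xi_j(x)\in\{0,1\}$. Ky Fan's inequality for partial sums of eigenvalues gives $\int_0^\infty\Xi_j(x)\,dx\le\Lambda\beta_j$.

Multiplying $\nu$ by $e^t$ multiplies $G_\square$ and $B$ by $e^t$. Hence $\Xi[e^t\nu]=\sum_j\Xi_j(e^{-t})$ for almost every $t$. The $j$th term has norm at most $(e\Lambda\beta_j)^s$ in $L^{1/s}[0,1]$, and the result follows from Minkowski's inequality.
\end{proof}

\subsection{Moment estimates}

The next lemma is false for Lebesgue measure, and relies on $\gamma>0$.

\begin{lemma}\label{lem:S}
There is $s_0<1/2$ with $\xi(s_0)>d$ such that $\bE S[M]^{1/s}<\infty$ for all $s\in[s_0,1/2)$.
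\end{lemma}

\begin{proof}
Put $Z_n=\sum_{R\in\mathcal R_n}M(R)^s$ and $M_n=\bE[M|\cF_n]$. The measure $M_n$ has density $2^{-n\gamma^2/2}e^{\gamma g_{0,n\log2}}$. As $2s<1$, the function $(x,y)\mapsto x^sy^s$ is concave. So, for $R,R'\in\mathcal R_n$,
\[
\bE[M(R)^sM(R')^s]\le\bE[M_n(R)^sM_n(R')^s]\le C2^{-2n\xi(s)}\big(|x_R-x_{R'}|+2^{-n}\big)^{-\gamma^2s^2}.
\]
The last bound is proved as in Lemma \ref{lem:gauss}, weighting by the values of $g_{0,n\log2}$ at both $x_R$ and $x_{R'}$. Their covariance is at most $C-\log(|x_R-x_{R'}|+2^{-n})$. The squares lie along four segments and $\gamma^2s^2<1$, so summing gives
\[
\|Z_n\|_2\le C2^{-n(\xi(s)-1)}.
\]
Minkowski's inequality gives the crude bound $\|Z_n\|_{2\bar q}\le C2^n$. As $s\uparrow1/2$ we have $1/s\downarrow2$ and $\xi(s)-1\to\gamma^2/8>0$. Interpolating between the two bounds therefore shows that $\|Z_n\|_{1/s}$ decays exponentially in $n$, for all $s$ close enough to $1/2$. For such $s$ we also have $\xi(s)>d$.
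\end{proof}

From now until Section 6, unless we say otherwise, $\nu=e^\psi M$. For $L=2,3$ let
\[
\phi_L=N_\square[\nu]-\sum_QN_Q[\nu]\ge0,
\]
where the sum is over the $L^2$ subsquares. The \emph{characteristic} of our branching process is $\phi=\phi_2$. We write $\phi_Q$ for the corresponding quantity in a dyadic square $Q$.

\begin{proposition}\label{prop:cut}
Let $s\in[s_0,1/2)$ and $1\le p<1/s$. Then $\|\Xi[\nu]\|_p$, $\|\phi_2\|_p$ and $\|\phi_3\|_p$ are all $O(m^s)$. Moreover,
\begin{equation}\label{eq:phi}
\bE\phi^p=O(m^q)\qquad\text{for }sp\le q<sp+\bar q(1-sp),
\end{equation}
and almost surely $N_\square[\nu]=\sum_{n\ge0}\sum_{Q\in\cD_n}\phi_Q$.
\end{proposition}

Note that the upper limit for $q$ in \eqref{eq:phi} is greater than $1$.

\begin{proof}
Let $t\in[0,1]$. Lemma \ref{lem:CM} with $\chi=-t$, and H\"older's inequality, give $\|\Xi[\nu]\|_p\le C\|\Xi[e^t\nu]\|_{1/s}$. Raise this to the power $1/s$ and integrate over $t$. By Lemmas \ref{lem:shift} and \ref{lem:S},
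\[
\|\Xi[\nu]\|_p\le C\|S[\nu]\|_{1/s}\le Ce^{s\max\psi}=O(m^s).
\]
The bounds for $\phi_2$ and $\phi_3$ now follow from Lemma \ref{lem:bracket} and \eqref{eq:weight}.

The logarithmic bound on the Green function and Schur's test give
\[
\|G_\square\|\le C\sum_{n\ge0}\max_{Q\in\cD_n}\nu(Q).
\]
The $n$th term has $L^{\bar q}$ norm at most $Ce^{\max\psi}2^{n(2-\xi(\bar q))/\bar q}$, and this is summable. Therefore
\begin{equation}\label{eq:small}
\bP(N_\square[\nu]\ge1)\le\bE\|G_\square\|^{\bar q}=O(m^{\bar q}).
\end{equation}
As $\phi\le N_\square[\nu]$, H\"older's inequality gives, for $p<p'<1/s$,
\[
\bE\phi^p\le\|\phi\|_{p'}^p\,\bP(N_\square[\nu]\ge1)^{1-p/p'}=O(m^{sp+\bar q(1-p/p')}).
\]
Taking $p'$ close to $1/s$ proves \eqref{eq:phi}. Finally, $\sum_{Q\in\cD_n}N_Q[\nu]$ is non-increasing in $n$. By \eqref{eq:small} and \eqref{eq:weight} it is non-zero with probability at most $2^{n(2-\xi(\bar q))}O(m^{\bar q})$. So it eventually vanishes, which proves the last claim.
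\end{proof}

\section{Mean spectral asymptotics}

\subsection{Convergence rate in the renewal theorem}

The following renewal theorem will be used for both the mean and the variance.

\begin{lemma}\label{lem:renewal}
Let $0<q_0<1<q_1<4/\gamma^2$ and $0<\theta\le1$, with $\xi(q_0)>2-\theta$. Let $a=O(m^{q_1})$ be a measurable function of the type, and put
\[
f_L(\psi)=a(\psi)-\sum_Q\bE a(\psi_Q),
\]
where the sum is over the $L^2$ subsquares. Suppose that $f_2=O(m^{q_0})$ and that
\begin{equation}\label{eq:holder}
|f_2(\psi+\chi)-f_2(\psi)|\le\|\chi\|_{C^1}^\theta\,O(m^{q_0})\qquad\text{whenever }\|\chi\|_{C^1}\le1.
\end{equation}
Then there are constants $c\in\R$ and $q_2\in(q_0,1)$ such that
\[
a(\psi)-c\int_\square e^\psi dx=O(m^q)\qquad\text{for }q_2\le q\le1.
\]
If in addition $f_3=O(m^{q_0})$, then any $q_2\in(q_0,1)$ may be taken.
\end{lemma}

\begin{proof}
By \eqref{eq:weight}, $f_2=O(m^{q_1})$, so $f_2=O(m^q)$ for all $q\in[q_0,q_1]$. Iterating the definition of $f_2$, and using $\xi(q_1)>2$ for the remainder, we get
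\begin{equation}\label{eq:series}
a(\psi)=\sum_{n\ge0}\sum_{Q\in\cD_n}\bE f_2(\psi_Q).
\end{equation}
It follows that $a=O(m^q)$ for all $q\in(1,q_1]$. Write $\alpha(t)$ for the value of $a$ at the constant type $t$.

We first reduce to constant types. For $x\in Q\in\cD_n$, let $\psi^x$ be the constant type $\psi(x)$. The difference $\chi=\psi_Q-\psi^x_Q$ is deterministic, and $\|\chi\|_{C^1}\le C2^{-n}\|\nabla\psi\|_\infty$. Use \eqref{eq:holder} if $\|\chi\|_{C^1}\le1$, and the bound $f_2=O(m^{q_0})$ otherwise. In both cases \eqref{eq:weight} gives
\[
\bE|f_2(\psi_Q)-f_2(\psi_Q^x)|\le2^{-n(\theta+\xi(q_0))}O(m^{q_0}).
\]
By stationarity, for a constant type all $4^n$ terms of level $n$ in \eqref{eq:series} are equal. Average the last estimate over $x\in Q$ and sum over $Q$ and $n$. As $\theta+\xi(q_0)>2$, we obtain
\begin{equation}\label{eq:freeze}
a(\psi)=\int_\square\alpha(\psi(x))\,dx+O(m^{q_0}).
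\end{equation}

Now apply \eqref{eq:freeze} to the offspring of the constant type $t$. If $f_L=O(m^{q_0})$, this gives the renewal equation
\[
\alpha(t)=L^2\,\bE\alpha(t+V_L)+r_L(t),\qquad|r_L(t)|\le C\min\{e^{q_0t},e^{q_1t}\},
\]
where $V_L$ is normal with mean $-(2+\gamma^2/2)\log L$ and variance $\gamma^2\log L$. The transform $\hat\alpha(z)=\int_\R e^{-zt}\alpha(t)\,dt$ converges for $1<\mathrm{Re}\,z<q_1$, and there
\begin{equation}\label{eq:mellin}
\hat\alpha(z)=\frac{\hat r_L(z)}{1-L^{2-\xi(z)}}.
\end{equation}
The function $\hat r_L$ is analytic in the strip $q_0<\mathrm{Re}\,z<q_1$ and bounded on closed substrips. So $\hat\alpha$ extends meromorphically to this strip. Since
\[
|2^{2-\xi(x+iy)}|=2^{2-\xi(x)-\gamma^2y^2/2},
\]
it has finitely many poles there. The only possible pole with real part at least $1$ is a simple one at $z=1$. Choose $q_2\in(q_0,1)$ to the right of all the other poles.

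If \eqref{eq:mellin} also holds for $L=3$, then at any pole both $(2-\xi(z))\log2$ and $(2-\xi(z))\log3$ lie in $2\pi i\mathbb Z$. This forces $\xi(z)=2$, and so $z=1$. In that case any $q_2\in(q_0,1)$ will do.

The function $\alpha-r_2$ is a Gaussian convolution of $\alpha$, and so is continuous. Its transform $2^{2-\xi(z)}\hat\alpha(z)$ has Gaussian decay in the imaginary direction. Inverting it and moving the contour to $\mathrm{Re}\,z=q_2$ gives $|\alpha(t)-ce^t|\le Ce^{q_2t}$ for all $t\in\R$. Together with \eqref{eq:freeze}, this proves the claim when $m\ge1$. When $m\le1$ the claim follows from $a=O(m^{q_1})$.
\end{proof}

For small $\gamma$ the equation $2^{2-\xi(z)}=1$ has non-real roots with real part between $1/2$ and $1$. Roots of this kind destroy the central limit theorem for some of the strings in \cite{CCH}. Here they come only from the choice of a dyadic grid, and the triadic grid serves to remove them.

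\subsection{The mean}

For the rest of the paper we fix $s\in(s_0,1/2)$.

\begin{proposition}\label{prop:mean}
There is a constant $c\ge0$ such that the random variable $Y=N_\square[\nu]-c\,\nu(\square)$ has mean
\[
y(\psi):=\bE Y=O(m^q)\qquad\text{for }s\le q\le1.
\]
\end{proposition}

\begin{proof}
Take $a(\psi)=\bE N_\square[\nu]$, so that $f_L=\bE\phi_L$. By Proposition \ref{prop:cut}, $f_2$ and $f_3$ are $O(m^{s_0})$. Also $\bE\phi=O(m^{q_1})$ for some $q_1\in(1,\bar q)$, and summing over dyadic squares gives $a=O(m^{q_1})$. Since $\phi$ is a function of $\nu$, Lemma \ref{lem:CM} gives
\[
|f_2(\psi+\chi)-f_2(\psi)|\le\|\phi\|_2\|Z_\chi-1\|_2\le\|\chi\|_{C^1}O(m^{s_0}).
\]
As $\xi(s_0)>1$, Lemma \ref{lem:renewal} applies with $\theta=1$, $q_0=s_0$ and $q_2=s$. It remains to note that $\bE\nu(\square)=\int_\square e^\psi dx$.
\end{proof}

\section{Variance asymptotics}

\subsection{Centring the process}

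Following \cite{CCH}, we put
\[
\bar Y=Y-y(\psi),\qquad\zeta=\phi+\sum_{Q\in\cD_1}y(\psi_Q)-y(\psi).
\]
We write $Y_Q$, $\bar Y_Q$ and $\zeta_Q$ for the same quantities in a dyadic square $Q$. Then
\begin{equation}\label{eq:recursion}
Y=\phi+\sum_{Q\in\cD_1}Y_Q,\qquad\bar Y=\zeta+\sum_{Q\in\cD_1}\bar Y_Q.
\end{equation}
If $Q$ has level $n$, then $\bar Y_Q$ and $\zeta_Q$ have mean zero given $\cF_n$.

We now fix some exponents. For a small $\epsilon>0$ let
\[
q_*=1+\epsilon,\qquad p_*=2+\tfrac34\kappa\epsilon,\qquad b=q_*/p_*,\qquad\tau=1/\kappa-1/4>0.
\]
We have $\xi(q_*)=2+\kappa\epsilon-\gamma^2\epsilon^2/2$, and hence $q_*+\tau(2-\xi(q_*))=1+\kappa\epsilon/4+\tau\gamma^2\epsilon^2/2$. So we may choose $\epsilon$ small enough that
\begin{equation}\label{eq:exponents}
\begin{gathered}
p_*<\min\{3,1/s,\xi(q_*)\},\qquad sp_*<q_*<sp_*+\bar q(1-sp_*),\\
1<2b<\bar q,\qquad s+3b<2,\qquad q_*+\tau(2-\xi(q_*))<p_*/2.
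\end{gathered}
\end{equation}
In particular $s+b<1$. By Propositions \ref{prop:cut} and \ref{prop:mean}, and \eqref{eq:weight},
\begin{equation}\label{eq:zeta}
\|\phi\|_{p_*}+\|\zeta\|_{p_*}=O(m^q)\qquad\text{for }s\le q\le b.
\end{equation}

\begin{lemma}\label{lem:apriori}
We have $\|\bar Y\|_{p_*}=O(m^b)$ and $\|Y\|_{p_*}=O(m^b)$.
\end{lemma}

\begin{proof}
The remainder after $n$ iterations of \eqref{eq:recursion} is
\[
\sum_{Q\in\cD_n}\bar Y_Q=\sum_{Q\in\cD_n}\big(N_Q[\nu]-\bE[N_Q[\nu]\,|\,\cF_n]\big)-c\big(\nu(\square)-\bE[\nu(\square)\,|\,\cF_n]\big).
\]
This tends to $0$ in $L^1$, by the last part of Proposition \ref{prop:cut} and martingale convergence. So $\bar Y=\sum_n\sum_{Q\in\cD_n}\zeta_Q$.

Split $\cD_n$ into four classes, each consisting of squares that do not touch. Given $\cF_n$, the $\zeta_Q$ in one class are independent and centred. The inequalities of Marcinkiewicz--Zygmund and Minkowski give, for $p\ge2$,
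\begin{equation}\label{eq:MZ}
\Big\|\sum_{Q\in\cD_n}\zeta_Q\Big\|_p^2\le C\sum_{Q\in\cD_n}\|\zeta_Q\|_p^2.
\end{equation}
For $p=p_*$, \eqref{eq:zeta} and \eqref{eq:weight} bound the right-hand side by $4^{n(1-\xi(q_*)/p_*)}O(m^{2b})$. This decays geometrically, which proves the first claim. The second follows because $y=O(m^b)$.
\end{proof}

Next we show that neighbouring squares are almost uncorrelated.

\begin{lemma}\label{lem:cov}
Let $s+b\le r\le1$. There is a function $w=O(m^r)$ such that, for distinct dyadic squares $Q,Q'$ of level $n$ with arbitrary $\cF_n$-measurable types,
\[
\big|\bE[\bar Y_Q\bar Y_{Q'}|\cF_n]\big|\le w(\psi_Q)+w(\psi_{Q'}).
\]
The left-hand side is zero if the squares do not touch.
\end{lemma}

\begin{proof}
The last statement follows from conditional independence. Let $R\subseteq Q$ and $R'\subseteq Q'$ be touching dyadic squares of level $n+j$. By \eqref{eq:recursion},
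\[
\bar Y_R\bar Y_{R'}=\zeta_R\bar Y_{R'}+(\bar Y_R-\zeta_R)\zeta_{R'}+\sum_{P,P'}\bar Y_P\bar Y_{P'},
\]
where $P$ and $P'$ run over the offspring of $R$ and $R'$. Only touching pairs $P,P'$ contribute to the conditional mean.

For the first two terms we use the Cauchy--Schwarz inequality given $\cF_{n+j}$. We have $\|\zeta\|_2=O(m^{r-b})$ and $\|\zeta\|_2+\|\bar Y\|_2=O(m^b)$. Since $x^{r-b}y^b\le x^r+y^r$, the conditional means of these terms are bounded by $w_0(\psi_R)+w_0(\psi_{R'})$, for some $w_0=O(m^r)$.

There are at most $C2^j$ touching pairs $R,R'$ of level $n+j$. By \eqref{eq:weight}, iterating the identity produces the series $\sum_j2^{j(1-\xi(r))}$, which converges because $r>1/2$. The remainder after $j$ steps is at most a multiple of $2^{j(1-\xi(2b))}$, and so tends to $0$.
\end{proof}

\subsection{Variance convergence}

\begin{proposition}\label{prop:var}
There is a constant $\sigma\ge0$ such that, for all $r\le1$ sufficiently close to $1$,
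\[
\bE Y^2=\sigma^2\int_\square e^\psi dx+O(m^r).
\]
The same holds with $\bar Y$ in place of $Y$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:renewal} to $a(\psi)=\bE Y^2$, which is $O(m^{2b})$. Here $f_2=\bE\rho$, where
\[
\rho=Y^2-\sum_{Q\in\cD_1}Y_Q^2=\phi^2+2\phi\sum_{Q}Y_Q+\sum_{Q\ne Q'}Y_QY_{Q'}.
\]
The first two terms on the right have mean $O(m^{s+b})$, by \eqref{eq:zeta} and Lemma \ref{lem:apriori}. For the third,
\[
\bE[Y_QY_{Q'}]=\bE[\bar Y_Q\bar Y_{Q'}]+\bE[y(\psi_Q)y(\psi_{Q'})]=O(m^{s+b}),
\]
by Lemma \ref{lem:cov} and Proposition \ref{prop:mean}. So $f_2=O(m^{s+b})$.

Also, $\rho$ is a function of $\nu$ and $\|\rho\|_{p_*/2}=O(m^{2b})$. Lemma \ref{lem:CM} therefore gives
\[
|f_2(\psi+\chi)-f_2(\psi)|\le\|\chi\|_{C^1}O(m^{2b}).
\]
The left-hand side is also $O(m^{s+b})$. The geometric mean of these two bounds is \eqref{eq:holder}, with $\theta=1/2$ and $q_0=(s+3b)/2$. We have $3/4<q_0<1$, so $\xi(q_0)>2q_0>3/2$. As $s+b\le q_0\le2b$, we also have $f_2=O(m^{q_0})$. This proves the first claim. The second follows because $y^2=O(m^r)$ for $2s\le r\le1$.
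\end{proof}

\subsection{Positivity of the variance}

\begin{proposition}\label{prop:pos}
The constant $\sigma$ is strictly positive.
\end{proposition}

\begin{proof}
Take the constant type $\log\lambda$, so that $\nu=\lambda M$, and write $Y(\lambda)$ for $Y$. Suppose that $\sigma=0$. Then $\|Y(\lambda)\|_2\le C\lambda^{r/2}$ for some $r\in(0,1)$ and all $\lambda>0$.

Let $A=J_\square^*J_\square$. This is the operator on $H^1_0(\square)$ with $\langle u,Au\rangle=\int u^2d\nu$. Let $f(x)=\log(1+x)-x/(1+x)$, so that $f'(x)=x/(1+x)^2$, and consider
\[
T[\nu]=\Tr f(A)-c\,\nu(\square)=\int_0^\infty f'(x)Y(\lambda/x)\,dx.
\]
Minkowski's inequality gives $\|T\|_2\le C\lambda^{r/2}$. We will reach a contradiction by showing that $\|T\|_2$ is at least a positive multiple of $\sqrt\lambda$, for large $\lambda$.

Let $\eta>0$, to be chosen below. Points have zero capacity in the plane. So there are a disc $\mathsf B\supseteq B(0,3)$ and a Lipschitz function with values in $[0,1]$ which equals $1$ on $\square$, vanishes outside $\mathsf B$, and has Dirichlet energy at most $\eta$. For $Q\in\cD_n$ put $\mathsf B_Q=x_Q+2^{-n}\mathsf B$, and let $u_Q$ be the corresponding translate and dilate of this function. We consider only squares with $\mathsf B_Q\subset\square$.

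Let $w_Q$ be the indicator of $(n\log2,(n+1)\log2)\times Q$, normalised in $L^2$, and put $W_Q=W(w_Q)$. These are independent standard normal variables, and $W_Q$ is independent of $\cF_n$. Adding $tw_Q$ to $W$ multiplies $\nu$ by $e^{t\chi_Q}$, where
\[
c_1\one_Q\le\chi_Q\le c_2\one_{\mathsf B_Q}.
\]
The constants $c_1$ and $c_2$ depend only on $k$ and $\gamma$.

\emph{Step 1: the effect of adding mass to $Q$.} Let $v\in H^1_0(\square)$ represent the functional $u\mapsto\nu(Q)^{-1/2}\int_Qu\,d\nu$. Then $\langle v,u\rangle^2\le\int_Qu^2d\nu\le\langle u,Au\rangle$. For $t>0$, multiplying $\nu$ by $e^{t\chi_Q}$ therefore increases $A$ by at least $tc_1\,v\otimes v$. As $f$ is increasing, the lower right derivative of $\Tr f(A)$ at $t=0$ is at least $c_1\langle v,f'(A)v\rangle$. With $u=(1+A)^{-1}v$ we have
\[
\langle v,f'(A)v\rangle=\langle u,Au\rangle\ge\langle v,(1+A)^{-1}v\rangle^2.
\]
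By the Cauchy--Schwarz inequality,
\[
\langle v,(1+A)^{-1}v\rangle\ge\frac{\langle v,u_Q\rangle^2}{\langle u_Q,(1+A)u_Q\rangle}\ge\frac{\nu(Q)}{\eta+\nu(\mathsf B_Q)}.
\]
For $E\in\cF_n$, the Cameron--Martin formula shows that $\bE[T\one_EW_Q]$ is the derivative at $t=0$ of $\bE[\one_ET[e^{t\chi_Q}\nu]]$. Fatou's lemma now gives
\begin{equation}\label{eq:ibp}
\bE[T\one_EW_Q]\ge\bE\Big[\one_E\Big(c_1\Big(\frac{\nu(Q)}{\eta+\nu(\mathsf B_Q)}\Big)^2-cc_2\,\nu(\mathsf B_Q)\Big)\Big].
\end{equation}

\emph{Step 2: a good event.} Extend $\psi_Q$ to $\overline{\mathsf B}$ by the formula \eqref{eq:offspring}. Fix a continuous function $\psi^*$ on $\overline{\mathsf B}$ with $e^{\psi^*}=\eta/2$ on $\square$ and $\int_{\mathsf B}e^{\psi^*}\le3\eta/4$. Let
\[
E_Q=\Big\{\sup_{\overline{\mathsf B}}|\psi_Q-\psi^*|<1/4\Big\}\in\cF_n.
\]
On this event $\nu(Q)\ge\eta M_Q(\square)/4$ and $\bE[\nu(\mathsf B_Q)|\cF_n]\le\eta$. Choose $c_3$ such that $\bP(M(\square)\ge c_3)\ge3/4$. On $E_Q$, with conditional probability at least $1/2$, we have both $M_Q(\square)\ge c_3$ and $\nu(\mathsf B_Q)\le4\eta$. The ratio in \eqref{eq:ibp} is then at least $c_3/20$. Hence
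\[
\bE[T\one_{E_Q}W_Q]\ge\big(c_1c_3^2/800-cc_2\eta\big)\bP(E_Q).
\]
We fix $\eta$ so small that the bracket is a positive number $c_4$. The variables $\one_{E_Q}W_Q$ are orthogonal in $L^2(\bP)$, with squared norms $\bP(E_Q)$. Bessel's inequality therefore gives
\begin{equation}\label{eq:bessel}
\|T\|_2^2\ge c_4^2\sum_Q\bP(E_Q).
\end{equation}

\emph{Step 3: there are many good squares.} Let $\lambda$ be large, and let $n$ be such that $|\kappa n\log2-\log\lambda|\le\sqrt{\log\lambda}$. Write $\psi_Q=\psi^\circ+\varphi$, where
\[
\varphi=\gamma g_{(n-1)\log2,\,n\log2}(x_Q+2^{-n}\cdot).
\]
The field $\varphi$ is independent of $\psi^\circ$, and its law does not depend on $n$, $Q$ or $\lambda$. This law has full support in $C(\overline{\mathsf B})$. Indeed, a signed measure $\pi$ on $\overline{\mathsf B}$ that annihilates the Cameron--Martin space satisfies $k_t*\pi=0$ for some $t$. The entire function $\hat\pi$ then vanishes near the origin, so $\pi=0$.

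For $\Theta>0$, the functions with $|\psi^\circ(0)|\le1$ and $\sup_{\mathsf B}|\nabla\psi^\circ|\le\Theta$ form a relatively compact subset of $C(\overline{\mathsf B})$. So $\bP(E_Q|\psi^\circ)$ is bounded below on this set by a positive constant depending on $\Theta$.

The variable $\psi^\circ(0)$ is normal, with variance $\gamma^2(n-1)\log2$ and mean
\[
-\gamma^2n\log2-(\kappa n\log2-\log\lambda).
\]
For our range of $n$, its density on $[-1,1]$ is therefore at least
\[
c_5n^{-1/2}\exp\big(-\tfrac12\gamma^2n\log2-(\kappa n\log2-\log\lambda)\big)=c_5n^{-1/2}\lambda4^{-n}.
\]
Condition on any value of $\psi^\circ(0)$ in $[-1,1]$. This value differs from the mean by at most a constant times the variance, and the covariance of $\psi^\circ(0)$ with $\nabla\psi^\circ$ is bounded on $\mathsf B$. So the conditional mean of $\nabla\psi^\circ$ is bounded on $\mathsf B$, while its covariance only decreases. As in Lemma \ref{lem:gauss}, $\sup_{\mathsf B}|\nabla\psi^\circ|\le\Theta$ with conditional probability at least $1/2$, for some $\Theta$ independent of $n$, $Q$ and $\lambda$.

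We conclude that $\bP(E_Q)\ge c_6n^{-1/2}\lambda4^{-n}$. There are at least $4^n/2$ admissible squares of level $n$, and at least $c_7\sqrt{\log\lambda}$ admissible values of $n$. So the right-hand side of \eqref{eq:bessel} is at least $c_8\lambda$. This is the required contradiction.
\end{proof}

\section{Spectral central limit theorem}

We now return to the free field and take $\nu=\lambda\mu$, with $\lambda\ge1$. By Lemma \ref{lem:GFF}, the results above apply conditionally inside each Whitney square of $D$. Besides them, we need the normal approximation of Chen and Shao \cite[Theorem 2.6]{CS}, in the following form. Let $(X_i)$ be finitely many centred variables indexed by points of $\mathbb Z^2$. Suppose that any two subfamilies whose index sets are at $\ell^\infty$ distance greater than $1$ are independent, and that $\sum_iX_i$ has variance $1$. Then, for $2<p\le3$, the distribution function of $\sum_iX_i$ is uniformly within $C\sum_i\bE|X_i|^p$ of the standard normal one.

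\begin{proof}[Proof of Theorem \ref{thm:main}]
For now define $X(\lambda)$ using the constant $c$ of Proposition \ref{prop:mean}. By Lemma \ref{lem:bracket},
\begin{equation}\label{eq:split}
X(\lambda)=\Xi_D+\sum_{Q\in\cW}Y_Q,\qquad\text{where}\quad0\le\Xi_D\le\sum_{Q\in\cW}\Xi_Q[\nu].
\end{equation}
Let $Q\in\cW$ have level $n$. Combining \eqref{eq:weightGFF} with Propositions \ref{prop:cut} and \ref{prop:mean}, and with the bound $\bE Y^2=O(m)$ from Proposition \ref{prop:var}, gives
\begin{equation}\label{eq:whitney}
\bE\,\Xi_Q[\nu]+\bE|y(\psi_Q)|\le C\lambda^s2^{-n\xi(s)},\qquad\bE|Y_Q|\le C\lambda^{1/2}2^{-n\xi(1/2)}.
\end{equation}
There are at most $C2^{nd}$ such squares, and $d<\xi(s)<\xi(1/2)$. Both bounds are therefore summable over $\cW$. It follows that
\[
\bE\,\Xi_D\le C\lambda^s,\qquad\bE|X(\lambda)|\le C\lambda^{1/2},\qquad|\bE X(\lambda)|\le C\lambda^s.
\]
The constant $c$ does not depend on $D$ or $U$. Comparing with \eqref{eq:BW} for a disc shows that $c=c_\gamma$.

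By Markov's inequality and the Borel--Cantelli lemma, $X(j^4)=O(j^{3+\epsilon'})$ almost surely, for every $\epsilon'>0$. As $N$ is monotone and $(j+1)^4-j^4=O(j^3)$, this completes the proof of (i).

For (ii), we claim that for every bounded measurable function $\Phi$ of $W$, and every $u\in\R$,
\begin{equation}\label{eq:stable}
\bE\big[\Phi\,e^{iuX(\lambda)/\sqrt\lambda}\big]\to\bE\big[\Phi\,e^{-u^2\sigma^2\mu(D)/2}\big].
\end{equation}
This is stable convergence to a normal variable with conditional variance $\sigma^2\mu(D)$. Since $\mu(D)>0$ almost surely, it implies (ii) with $\sigma_\gamma=\sigma$. This constant is positive by Proposition \ref{prop:pos}, and it does not depend on $D$ or $U$.

Let $V$ be the union of the Whitney squares of level at most $n_0$, and let $X_V$ be the sum of $Y_Q$ over these squares. By \eqref{eq:split} and \eqref{eq:whitney},
\[
\limsup_{\lambda\to\infty}\lambda^{-1/2}\,\bE|X(\lambda)-X_V|\le C2^{-n_0(\xi(1/2)-d)}.
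\]
Also $\mu(V)\uparrow\mu(D)$ as $n_0\to\infty$. So it is enough to prove \eqref{eq:stable} with $X_V$ and $\mu(V)$ in place of $X(\lambda)$ and $\mu(D)$, for fixed $n_0$.

Let $n=\lfloor\tau\log_2\lambda\rfloor$, which exceeds $n_0$ for large $\lambda$. Since $\tau\kappa<1$, we can choose $r\in(s+b,1)$ so close to $1$ that Proposition \ref{prop:var} applies and $\tau(2-\gamma^2r/2)<1$. Then
\begin{equation}\label{eq:level}
\lambda^r2^{n(2-\xi(r))}=o(\lambda).
\end{equation}
Let $\mathcal V_j$ be the set of dyadic squares of level $j$ that are contained in one of the Whitney squares making up $V$. Iterating \eqref{eq:recursion} down to level $n$ gives
\[
X_V=\sum_{Q\in\cW,\,Q\subseteq V}y(\psi_Q)+\sum_{j<n}\sum_{R\in\mathcal V_j}\zeta_R+\sum_{R\in\mathcal V_n}\bar Y_R.
\]
The first sum is $O(\lambda^s)$ in $L^1$. For the second, note that $\bE\zeta^2=O(m^r)$ by \eqref{eq:zeta}. As in \eqref{eq:MZ},
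\[
\Big\|\sum_{R\in\mathcal V_j}\zeta_R\Big\|_2^2\le C\lambda^r2^{j(2-\xi(r))}.
\]
These bounds increase geometrically with $j$. By \eqref{eq:level}, the second sum is $o(\sqrt\lambda)$ in $L^2$.

Call the third sum $X_n^*$. Given $\cF_n$, its terms are centred and have the dependence structure required in \cite{CS}. We have
\[
\sum_{R\in\mathcal V_n}\int_\square e^{\psi_R}dx=\lambda\,\bE[\mu(V)|\cF_n].
\]
Proposition \ref{prop:var}, Lemma \ref{lem:cov} and \eqref{eq:weightGFF} therefore give
\[
\bE\Big|\Var(X_n^*|\cF_n)-\sigma^2\lambda\,\bE[\mu(V)|\cF_n]\Big|\le C\lambda^r2^{n(2-\xi(r))}=o(\lambda).
\]
By martingale convergence, $\lambda^{-1}\Var(X_n^*|\cF_n)\to\sigma^2\mu(V)>0$ in probability. Lemma \ref{lem:apriori} and the last inequality in \eqref{eq:exponents} give
\[
\sum_{R\in\mathcal V_n}\bE|\bar Y_R|^{p_*}\le C\lambda^{q_*}2^{n(2-\xi(q_*))}=o(\lambda^{p_*/2}).
\]
Applying the normal approximation conditionally on $\cF_n$, we obtain
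\[
\bE\big[e^{iuX_n^*/\sqrt\lambda}\,\big|\,\cF_n\big]\to e^{-u^2\sigma^2\mu(V)/2}\quad\text{in probability}.
\]
Finally $\bE[\Phi|\cF_n]\to\Phi$ in $L^1$, because $n\to\infty$ with $\lambda$. This proves \eqref{eq:stable} for $X_V$, and with it the theorem.
\end{proof}

\end{document}
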